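# Global well-posedness of the nonlinear Schrödinger equation for the Anderson Hamiltonian in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing nonlinear Schrödinger equation on $\mathbb T^3$ with a white noise potential is almost surely globally well posed, in the energy space and in the operator domain, for all powers up to and including the energy-critical one. The main ingredient is a scale-invariant Strichartz estimate for the Anderson Hamiltonian.

## 1 Introduction

We study the random Cauchy problem
$$i\partial_tu=Hu+|u|^{p-1}u,\qquad u(0)=u_0,\qquad 1<p\le5,\tag{1.1}$$
on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. Here $H$ is the renormalized Anderson Hamiltonian, formally $-\Delta+\xi$ with $\xi$ a spatial white noise. We shift it so that $H\ge1$, which only changes solutions by a phase. Its sign is opposite to that in [GUZ].

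The operator was constructed by Allez and Chouk [AC] in two dimensions, and by Gubinelli, Ugurcan and Zachhuber [GUZ] and Labbé [La] in three. In two dimensions the nonlinear equation is globally well posed for all polynomial nonlinearities [DW, GUZ, TV, MZ1, Za]. In three dimensions [GUZ] gives local solutions for data in the domain of $H$. De Vecchi, Ji and Zachhuber [DJZ] obtained global results for Hartree nonlinearities. On $\mathbb R^3$, Mouzard and Zachhuber [MZ2] constructed energy solutions for power nonlinearities, but proved uniqueness only for Hartree equations. To our knowledge, global strong solutions and uniqueness of energy solutions on $\mathbb T^3$ were open even for $p=3$.

The Strichartz estimates in these works treat $H$ as a perturbation of the Laplacian. Heuristically, the noise scatters a wave of frequency $\lambda$ after a time $1/\lambda$, so such arguments stop at that time scale. Even a lossless estimate on that scale, as in [BGT], only reaches the cubic equation.

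Our main result is Theorem 3.1: **almost surely, for every $1<p\le5$, equation (1.1) is globally well posed for all data in $\mathscr D(\sqrt H)$, and it preserves $\mathscr D(H)$.** This is the range known for the flat torus without noise [HTT, IP]. The proof rests on Theorem 2.6, which gives
$$\|e^{-itH}e^{-H/\nu^2}f\|_{L^q([0,1];L^\infty)}\lesssim\nu^{\frac32-\frac2q}\|f\|_{L^2},\qquad q>\tfrac83 .$$
This is the Euclidean scaling, on a unit time interval and with no loss. As a byproduct, a normalized eigenfunction with eigenvalue $E$ is bounded by $C_\epsilon E^\epsilon$.

In Section 2 we remove the high frequencies of the noise by a ground state transform, and control the remaining modes by a local law for the resolvent. The transform is related to [MO], and we estimate it by a Gaussian Poincaré inequality in the spirit of [LOTT]. The local law uses the characteristic flow of random matrix theory [vSW]. Resolvent methods for the lattice Anderson model are developed in [BDH, OA, YY]. In particular, the flow, the entrywise squares of the resolvent and the fourth moments of its rows appear in [OA] and in the work of Yang and Yin [YY]. Those results do not cover the singular continuum operator, so we give a complete proof. We then pass to Strichartz estimates by splitting the propagator into an average over part of the noise and a remainder with a small kernel.

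In Section 3 we solve (1.1). For $p=5$ we use the Euclidean theorem of [CKSTT] and a concentration argument that draws on [Bo, Ta, IP]. We do not discuss the convergence of the regularized nonlinear flows.

We identify operators with their kernels, and functions with multiplication operators. We write $\|X\|=\|X\|_{2\to2}$ and $\|X\|_\star=\max(\|X\|_{1\to2},\|X\|_{2\to\infty})$. The pointwise product of two kernels is $X\circ Y$. By Schur's test,
$$\|X\circ Y\|_{\ell\to\ell}\le\|X\|_\star\|Y\|_\star,\qquad1\le\ell\le\infty.\tag{1.2}$$
We put $e_n=e^{2\pi in\cdot x}$, and $\Delta_K$ is the Littlewood–Paley block at dyadic frequency $K\geq1$. We fix a smooth radial $0\le\psi\le1$, equal to $1$ on the unit ball and supported in its double. The Fourier multiplier $\psi(n/K)$ is denoted by $\psi_K$.

## 2 The Anderson Hamiltonian in three dimensions

### 2.1 The operator and the ground state transform

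We use the following result of [GUZ, Section 2.2]; see also [La]. There are constants $c_\varepsilon$ such that, almost surely along a sequence $\varepsilon\to0$, the operators $-\Delta+\psi_{1/\varepsilon}\xi+c_\varepsilon$ have a common lower bound and converge in the norm resolvent sense to a self-adjoint operator $A$. In particular the bottoms of the spectra converge.

For a continuous $\phi>0$, let $H_\phi$ be the operator of the form $\int\phi^2|\nabla(u/\phi)|^2$ on $\phi H^1$. If $\zeta$ is smooth and $\phi$ is the ground state of $-\Delta+\zeta$, with eigenvalue $E_0$, then $-\Delta+\zeta=H_\phi+E_0$.

**Lemma 2.1.** *Let $\zeta$ be a real stationary centered Gaussian field whose spectral density is at most $1$, is finitely supported, and vanishes for $|n|\le N$. Let $e^W$, with $\int W=0$, be the ground state of $-\Delta+\zeta$. For all $\epsilon,k>0$, with probability at least $1-C_{\epsilon,k}N^{-k}$,*
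$$\|W\|_{C^{1/4}}\le1,\qquad\|W\|_\infty\le N^{-\frac12+\epsilon},\qquad\|\Delta_KW\|_\infty\le K^{-\frac12}N^{-\frac12+\epsilon}\quad(K\le N/4).$$

*Proof.* It suffices to obtain $6\epsilon$ in place of $\epsilon$, for small $\epsilon$. Fix $\ell>3/\epsilon$ and put
$$\|W\|_B^\ell=\sum_KK^{(1/2-2\epsilon)\ell}\|\Delta_KW\|_\ell^\ell.$$
This norm controls the $C^{1/2-3\epsilon}$ norm.

Differentiate $\Delta W+|\nabla W|^2=\zeta-E_0$ in a unit direction of the underlying standard Gaussian vector. With $\rho=e^{2W}$,
$$\operatorname{div}(\rho\nabla\dot W)=\rho(h-\dot E_0),\qquad\dot E_0=\textstyle\int\rho h/\int\rho,$$
where $\|h\|_2\le1$ and $h$ has no frequencies $|n|\le N$.

Suppose $\|W\|_B\le2\delta$, with $\delta$ a small constant. For $0\le b\le\frac12-4\epsilon$ and $3/m=\frac12+b$ we have $\|\rho h\|_{W^{-1,m}}\lesssim\|\rho h\|_{H^{-b}}\lesssim N^{-b}$. As $\rho$ is uniformly close to $1$, the Calderón–Zygmund inequality gives $\|\nabla\dot W\|_m\lesssim N^{-b}$. Consequently
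$$\Delta\dot W-h=(\rho-1)h-\rho\dot E_0-\operatorname{div}((\rho-1)\nabla\dot W)$$
is $O(\|W\|_\infty)$ in $W^{-1,6}$. By Bernstein's inequality,
$$\|\Delta_K\dot W\|_\infty\lesssim K^{-\frac12+b}N^{-b},\qquad\|\Delta_K\dot W\|_\infty\lesssim K^{-\frac12}\|W\|_\infty\quad(K\le N/4).\tag{2.1}$$
Taking $b=\epsilon$ gives $\|\dot W\|_B\lesssim N^{-\epsilon}$.

Let $\theta$ be a Lipschitz function of $\|W\|_B$, equal to $1$ below $\delta$ and to $0$ above $2\delta$. By stationarity, $\theta\Delta_KW(x)$ is centered. Lemma A.1 gives, for every finite $m\geq2$,
$$\|\theta\Delta_KW(x)\|_{L^m(\mathbb P)}\lesssim K^{-\frac12+b}N^{-b}+N^{-\epsilon}\|1_{\delta\le\|W\|_B\le2\delta}\Delta_KW(x)\|_{L^m(\mathbb P)}.\tag{2.2}$$
With $m=\ell$ and $b=\epsilon$, integration in $x$ and summation in $K$ yield $\mathbb E\,\theta^\ell\|W\|_B^\ell\lesssim N^{-\epsilon\ell}$.

The variable $\min(\|W\|_B,\delta)$ is $CN^{-\epsilon}$-Lipschitz, so it concentrates around its mean. By the last bound, that mean cannot equal $3\delta/4$ when $N$ is large. The same holds for $\kappa\zeta$ with $0\le\kappa\le1$. The mean is continuous in $\kappa$ and vanishes at $\kappa=0$, so it stays below $3\delta/4$. Hence $\mathbb P(\|W\|_B\ge\delta)\le e^{-cN^{2\epsilon}}$.

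The last term of (2.2) is therefore $O(K^{-1/4}N^{-10})$. Taking $b=\frac12-4\epsilon$ and $m$ large, Bernstein's and Markov's inequalities give $\|W\|_\infty\le N^{-1/2+5\epsilon}$ with the required probability. Repeating (2.2) with the second bound in (2.1) proves the last assertion. ∎

**Corollary 2.2.** *Almost surely, $A$ differs by a constant from an operator $H=H_\phi+V$, with $\phi>0$ Hölder continuous and $V\ge1$ smooth.*

*Proof.* Apply Lemma 2.1 to the modes $|n|>N$ of $\psi_{1/\varepsilon}\xi$. With probability at least $1-C/N$, we have $\|W_\varepsilon\|_{C^{1/4}}\le1$ for infinitely many $\varepsilon$ of the sequence. A subsequence of $W_\varepsilon$ converges uniformly, so the operators $H_{e^{W_\varepsilon}}$ converge in the norm resolvent sense. The modes $|n|\le N$ form a fixed smooth potential. The remaining constants converge because the bottoms of the spectra do. Now let $N\to\infty$. ∎

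This fixes $H$. Put $\mathscr H^s=\mathscr D(H^{s/2})$ and $S_\nu=e^{-H/\nu^2}$. The Sobolev inequality and Nash's heat kernel bound for divergence form operators give
$$\mathscr H^1\subset L^6,\quad\mathscr H^{1/2}\subset L^3,\quad\|S_\nu\|_{\ell\to m}\lesssim\nu^{\frac3\ell-\frac3m}\ (\ell\le m),\quad\|u\|_\infty^2\lesssim\|u\|_{\mathscr H^1}\|u\|_{\mathscr H^2}.\tag{2.3}$$

### 2.2 Splitting the noise

Fix $0<a\le1/100$. For large $\lambda$ put
$$L=\lambda^{1+a},\quad N=\lambda^{1+5a},\quad\beta=\lambda^{-a/4},\quad J=[\lambda^2/16,16\lambda^2],\quad P=\psi_L,\quad P^\perp=1-P.$$
We write $\lessapprox$ and $\tilde O$ for bounds up to powers of $\log\lambda$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\lambda^{-k})$ for every $k$. All estimates are uniform in $\varepsilon\le1/(2N)$.

In law, $\psi_{1/\varepsilon}\xi=\zeta+V_1$. Here $V_s$, $0\le s\le1$, is a Brownian motion with spectral density $s\psi(n/N)$, and $\zeta$ is an independent field as in Lemma 2.1. Let $\phi=e^W$ be the ground state for $\zeta$, and put
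$$H_s=H_\phi+V_s.$$
W.o.p. $\sup_s\|V_s\|_\infty\le N^{3/2}\log\lambda\le\lambda^{7/4}$. With $W^\flat=\psi_{2\lambda}W$ and $W^\sharp=W-W^\flat$, Lemma 2.1 gives w.o.p.
$$\|W\|_\infty+\|W^\sharp\|_\infty\le\lambda^{-\frac12-2a},\qquad\|\nabla W^\flat\|_\infty\le\lambda^{-2a}.\tag{2.4}$$
We condition on a realization of $\zeta$ satisfying (2.4). Put $\omega=e^{W^\sharp}$, $R=(H_\phi+\lambda^2)^{-1}$ and $R_0=(-\Delta+\lambda^2)^{-1}$.

**Lemma 2.3.** *(i) For $1\le\ell\le\infty$ we have $\|R-R_0\|_{\ell\to\ell}\lesssim\lambda^{-9/4}$ and $\|R-R_0\|_\star\lesssim\lambda^{-1}$. Consequently*
$$\|R\|_{\ell\to\ell}\lesssim\lambda^{-2},\quad\|R\|_\star\lesssim\lambda^{-\frac12},\quad\|P^\perp R\|_{\ell\to\ell}\lesssim\lambda^{-2-2a},\quad\|P^\perp R\|_\star\lesssim\lambda^{-\frac12-\frac a2}.\tag{2.5}$$
*(ii) Let $\lambda^2/17\le\operatorname{Re}z\le17\lambda^2$ and $\lambda\lesssim\operatorname{Im}z\le\lambda^2$. Put $M=(-\Delta-z)^{-1}$ and $\Lambda=|M|^{1/2}$. As forms,*
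$$\omega(H_\phi-z)\omega=-\Delta-z+\mathcal W,\qquad\|\Lambda\mathcal W\Lambda\|\lesssim\lambda^{-2a}.$$
*Moreover $G=(H_\phi-z)^{-1}$ satisfies $\|P(G-M)P\|_{1\to\infty}\lesssim\lambda^{1-a}$ and $\|PGP-M\|_\star\lesssim\lambda^{-a}$.*

*Proof.* (i) With $\mathsf D=(\nabla,\lambda)$ we have $R=\phi(\mathsf D^*\phi^2\mathsf D)^{-1}\phi$. The operator $\mathsf DR_0\mathsf D^*$ is bounded on $L^m$ for $1<m<\infty$, uniformly in $\lambda$. A Neumann series gives
$$(\mathsf D^*\phi^2\mathsf D)^{-1}-R_0=R_0\mathsf D^*T\,\mathsf DR_0,\qquad\|T\|_{m\to m}\lesssim_m\lambda^{-1/2}.$$
Also $\|\mathsf DR_0\|_{\ell\to m}\lesssim\lambda^{-1+3/\ell-3/m}$ when $0\le1/\ell-1/m<1/3$. Use $m=4$ for the norm $2\to\infty$ and $m=30$ for the norm $\infty\to\infty$. Duality and interpolation give the rest.

(ii) For $u=\omega v$, the form of $H_\phi$ is $\int\omega^2|\nabla v-v\nabla W^\flat|^2$. By (2.4), $\mathcal W$ is the form $2\int W^\sharp(|\nabla v|^2-z|v|^2)$, up to an error $O(\lambda^{-1-2a})\|\mathsf Dv\|_2^2$. This main term vanishes when both of its arguments have frequencies at most $\lambda$. Now $\|\mathsf D\Lambda\|\lesssim\lambda^{1/2}$, while $\mathsf D\Lambda$ is $O(1)$ on frequencies above $\lambda$. This bounds $\Lambda\mathcal W\Lambda$.

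It follows that $G=\omega(M+\Lambda T\Lambda)\omega$ with $\|T\|\lesssim\lambda^{-2a}$. Counting lattice points in unit shells gives $\|\Lambda f\|_2^2\lesssim L\|f\|_1^2+L^{-2}\|f\|_2^2$. Hence $\|\Lambda\omega P\|_{1\to2}\lesssim L^{1/2}$ and $\|\Lambda(\omega-1)P\|_{1\to2}\lesssim(L/\lambda)^{1/2}$. Together with $\|\Lambda\|\lesssim\lambda^{-1/2}$ and $\|P^\perp M\|_\star\lesssim L^{-1/2}$, this proves the last two bounds. ∎

### 2.3 A local law

Let $\varrho$ be the inverse Fourier transform of $\psi(\cdot/N)$ on $\mathbb R^3$, and put
$$\Sigma[Y]=\sum_n\psi(n/N)e_nYe_{-n},\qquad\sigma=\int_{\mathbb R^3}\frac{\varrho(h)}{4\pi|h|}\,dh=O(N).$$
The map $\Sigma$ multiplies a kernel by the periodization of $\varrho(x-y)$. Thus $\|\Sigma[Y]\|\lesssim\min(N^3\|Y\|,\|Y\|_{1\to\infty})$.

Fix $\lambda^{-2+2a}\le r\le1$. For $E\in J$ define
$$\mu=\frac{\sqrt E}{4\pi},\quad r_s=r+1-s,\quad\Psi=r_s^{-1/2},\quad z_s=E+(1-s)\sigma+ir_s\mu,$$
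$$G=(H_s-z_s)^{-1},\quad\tilde G=PGP,\quad M=(-\Delta-z_0)^{-1},\quad D=\Sigma[G]-\sigma-i\mu.$$
The kernels of these operators are symmetric. Itô's formula gives
$$dG=-G\,dV\,G+GDG\,ds.\tag{2.6}$$

We have $\operatorname{Im}\sqrt{z_0}\sim1$. Periodizing the Euclidean resolvent, for $x\in[-\frac12,\frac12]^3$ we get
$$M(x)=\frac{e^{i\sqrt{z_0}|x|}}{4\pi|x|}+O(1)=\frac{e^{i\sqrt E|x|}}{4\pi|x|}+O(\lambda^{5a}).\tag{2.7}$$
Therefore $\Sigma[M]-\sigma-i\mu$ is a Fourier multiplier with symbol
$$\int\varrho(h)M(h)\cos(2\pi k\cdot h)\,dh-\sigma-i\mu=O\big(\min(N,(\lambda^2+|k|^2)/N)\big).\tag{2.8}$$
Let $\mathsf E$ be the projection onto constants.

**Proposition 2.4.** *W.o.p., for all $s\in[0,1]$, $E\in J$ and $f\in L^2$,*
$$\|G-M-(R-R_0)\|_{1\to\infty}\lesssim\beta\lambda,\qquad\|DGf\|_2\lesssim\beta\lambda(\|Gf\|_2+\lambda^{-2}\|f\|_2).\tag{2.9}$$
*There is also $c_0>0$ such that, for fixed $E,E'\in J$, w.o.p. for all $s$,*
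$$\big\|r_s\,G(E)\circ\overline{G(E')}-\vartheta\,\mathsf E\big\|\lessapprox r_s^{c_0}+\beta,\qquad\vartheta=\frac{ir_s(\mu+\mu')}{E-E'+ir_s(\mu+\mu')}.\tag{2.10}$$

*Proof.* Fix $E$, and put $X=P(G-M)P$ and $\mathfrak d(x)=X(x,x)$. We work up to the first time at which
$$\|X\|_{1\to\infty}\le\beta\lambda\tag{2.11}$$
fails, and improve this bound. By Lemma 2.3, $\|X_0\|_{1\to\infty}\lesssim\lambda^{1-a}$.

The martingales below are band limited, so Lemma A.2 applies to them. Suprema in space are controlled by a grid of polynomial size.

*Step 1: consequences of (2.11).* The function $b=z_s+\lambda^2-V_s$ is $O(\lambda^2)$, and
$$G=R+RbG,\qquad G-R=RbR+Rb(G-R).\tag{2.12}$$
By (2.5),
$$\|P^\perp(G-R)\|_{1\to\infty}\lesssim\beta^2\lambda+\lambda^{-2a}\|G-R\|_{1\to\infty}.$$
The same holds for the transpose, and with $M-R_0$ in place of $G-R$. Also $\|M-R_0\|_{1\to\infty}\lesssim\lambda$ and $\|P(R-R_0)P\|_{1\to\infty}\lesssim L^3\lambda^{-9/4}$. We obtain first $\|G-R\|_{1\to\infty}\lesssim\lambda$, and then
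$$G=M+(R-R_0)+X+O_{1\to\infty}(\beta^2\lambda).\tag{2.13}$$
The kernel $R-R_0$ is real. The identity $GG^*=\operatorname{Im}G/(r_s\mu)$, together with (2.7) and (2.12), yields
$$\|G\|\lesssim\Psi^2/\lambda,\quad\|G\|_\star\le(1+C\beta)\Psi,\quad\|P^\perp G\|_\star\lesssim\lambda^{-2a}\Psi,\quad\|GP\|_{1\to\infty}\lesssim\lambda^{1+\frac32a}.\tag{2.14}$$
Thus the four kernels $G,PG,GP,\tilde G$ agree up to $O_\star(\lambda^{-2a}\Psi)$.

Cut $M$ at $|x|=\lambda^{-1/2}$ in (2.13). Each of the four kernels then becomes a sum $O_{1\to\infty}(\beta\lambda)+O_\star(\lambda^{-1/4})$. If $g$ is a row or column of one of them and $Y$ is one of them, it follows that
$$\|gY\|+\|Yg\|\lesssim\beta\Psi^2.\tag{2.15}$$
For $g_x=GP\delta_x$ and $\tilde g_x=\tilde G\delta_x$, the same splitting and (2.14) give
$$\|g_x\|_4^2+\|\tilde g_x\|_4^2\lesssim\beta\lambda\Psi,\qquad\|g_x-\tilde g_x\|_4^2\lesssim\beta^2\lambda\Psi.\tag{2.16}$$
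At $s=0$ the first bound holds with $\beta^2$ in place of $\beta$.

Since $4L\le N$, we have $\Sigma[X]P=\mathfrak dP$. Write $D=\mathfrak d+\mathcal R$. By (2.13),
$$\mathcal R=(\Sigma[M]-\sigma-i\mu)+(\Sigma[X]-\mathfrak d)P^\perp+O_{2\to2}(\beta^2\lambda+N^3\lambda^{-9/4}).$$
Then (2.8) and Lemma 2.3 give $\|\mathcal RR\|\lesssim\beta^2/\lambda$. By (2.12),
$$\|\mathcal RGf\|_2\lesssim\beta^2\lambda(\|Gf\|_2+\lambda^{-2}\|f\|_2).\tag{2.17}$$
So (2.11) implies (2.9). In particular $\|Dg_x\|_2\lesssim\beta\lambda\Psi$.

*Step 2: a Riccati equation.* Let $G'$ be either $G$ or $\overline{G(E')}$, where (2.11) is assumed at $E'$ as well. Put $\Theta=\tilde G\circ\tilde G'$. We claim that
$$d\Theta=(\Theta^2+\mathcal Y)\,ds+d\mathcal M,\qquad\|\mathcal Y\|\lesssim\beta\Psi^4,\qquad\|\mathcal Y\|_{1\to2}\lesssim\beta^2\lambda\Psi^3,\tag{2.18}$$
where $\mathcal M$ is a martingale.

The cross variation of the two factors is $\int\varrho(h)T_hT_h'\,dh$, where
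$$T_h(x,w)=(PG)(x,w)(PG')(x,w+h),\qquad T_h'(w,y)=(GP)(w,y)(G'P)(w+h,y).$$
Replacing all four factors by $\tilde G$ or $\tilde G'$ gives exactly $\Theta^2$, because $4L\le N$. By (1.2) and (2.14), this replacement costs $O(\lambda^{-2a}\Psi^4)$ in operator norm and $O(\lambda^{1-a/2}\Psi^3)$ in the norm $1\to2$.

The other drift terms are $(PGDGP)\circ\tilde G'$ and its counterpart. We have $\|PGDGP\|_\star\lesssim\beta\Psi^3$, which bounds their operator norm. Their columns satisfy $\|\tilde g'_x\,PG\,Dg_x\|_2\lesssim\beta\Psi^2\cdot\beta\lambda\Psi$ by (2.15). This proves (2.18).

With $\gamma_w=PG\delta_w$, the martingale is
$$d\mathcal M=-\int\big(\gamma_w\tilde G'\gamma_w+\gamma_w'\tilde G\gamma_w'\big)\,dV(w)\,dw.$$
By (2.15) and $\int|\gamma_w(x)|^2dw\lesssim\Psi^2$, its rate in the sense of Lemma A.2 is $O(\beta^2\Psi^6)$.

Put $Z=r_s\Theta$ and $\tau=\log(r_0/r_s)\lesssim\log\lambda$. Then w.o.p.
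$$dZ=(Z-1)Z\,d\tau+d\Upsilon,\qquad\|\Upsilon\|\lessapprox\beta,\qquad\|Z\|_{\ell\to\ell}\le1+C\beta.\tag{2.19}$$
The propagator generated by $Z-1$ has norm at most $e^{C\beta\tau}\le2$. Duhamel's formula for $Z-\Upsilon$ gives
$$\|Z_su\|_2\le2\|Z_0u\|_2+\tilde O(\beta)\|u\|_2.$$
By Lemma 2.3, $Z_0=r_0M\circ M'+O(\lambda^{-a})$.

If $G'=\overline G$, we cut $|M(x)|^2\lesssim|x|^{-2}$ at $|x|=\beta$ and obtain
$$\|Zu\|_2\lessapprox\beta\|u\|_2+\beta^{-1/2}\|u\|_1.\tag{2.20}$$
If $G'=G$, the $n$-th Fourier coefficient of $M(x)^2$ is
$$\int_0^1\sum_k(4\pi^2|k-tn|^2-\zeta_t)^{-2}\,dt,\qquad\zeta_t=z_0-4\pi^2t(1-t)|n|^2.$$
By Poisson summation, the inner sum is at most $|\zeta_t|^{-1/2}\sum_{j\in\mathbb Z^3}e^{-|j|\operatorname{Im}\sqrt{\zeta_t}}$. This is $O(\lambda^{-1/2})$, since $|\zeta_t|\gtrsim\lambda$ and $\operatorname{Im}\sqrt{\zeta_t}\ge\operatorname{Im}\sqrt{z_0}$. Hence
$$\|r_s\,\tilde G\circ\tilde G\|\lessapprox\beta.\tag{2.21}$$

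*Step 3: fourth moments.* Take $G'=\overline G$, so that $\Theta\delta_x=|\tilde g_x|^2$. Use (2.16), (2.20) and $\Psi\le\beta^4\lambda$. For $u=|g_x|^2$ and for $u=|\tilde g_x|^2$ they give $\|\Theta u\|_2\lessapprox\beta^2\lambda\Psi^3$.

The rate of the vector $\mathcal M\delta_x$ is at most
$$4\big\langle|\tilde g_x|^2,(PG\circ\overline{PG})|g_x|^2\big\rangle\lessapprox\beta^3\lambda^2\Psi^4.$$
Here we used $\|PG\circ\overline{PG}-\Theta\|\lesssim\lambda^{-2a}\Psi^2$. Integrate (2.18) applied to $\delta_x$, noting that $\int_0^s\Psi^3\lesssim\Psi$ and $\int_0^s\Psi^4\le\Psi^2$. With the second bound in (2.16), we find w.o.p.
$$\|g_x\|_4^2\lessapprox\beta^{3/2}\lambda\Psi.$$

*Step 4: closing the bootstrap.* The martingale part of $X(x,y)$ has rate at most $\|g_xg_y\|_2^2\lessapprox\beta^3\lambda^2\Psi^2$, and $\int_0^s\Psi^2=\tau$. By (2.6), (2.14) and (2.17), w.o.p.
$$X_s=\int_0^s\tilde G\,\mathfrak d\,\tilde G\,ds'+\tilde O_{1\to\infty}(\beta^{3/2}\lambda).\tag{2.22}$$
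On the diagonal this reads
$$\mathfrak d=\int_0^\tau(r_{s'}\tilde G\circ\tilde G)\,\mathfrak d\,d\tau'+\tilde O(\beta^{3/2}\lambda).$$
Iterate this identity $j$ times. The first $j$ terms are $\tilde O(\beta^{3/2}\lambda)$ in $L^\infty$, by the last bound in (2.19). The remainder is $\tilde O(\beta^j\lambda)$ in $L^2$, by (2.21), and has frequencies at most $4L$. Choose $j$ with $\beta^jL^{3/2}\le\beta^2$. Bernstein's inequality gives $\|\mathfrak d\|_\infty\lessapprox\beta^{3/2}\lambda$.

Then (2.22) gives $\|X\|_{1\to\infty}\lessapprox\beta^{3/2}\lambda$. By continuity, this holds w.o.p. for all $s\le1$. Since $X$ is Lipschitz in $E$ with a polynomial constant, a net gives (2.11), and hence (2.9), for all $E$.

*Step 5: two energies.* Take $G'=\overline{G(E')}$. The resolvent identity and (2.13) give
$$r_s(G\circ G')1=r_s\frac{(G-G')(x,x)}{z_s-\overline{z_s'}}=\vartheta+O(\beta).$$
By symmetry, $Z=\vartheta\mathsf E+Y+O(\beta)$ with $Y=(1-\mathsf E)Z(1-\mathsf E)$. Thus $Y$ also satisfies the equation in (2.19), with an error $\tilde O(\beta)$.

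We check that $\|Y_0\|\le1-2c_0$. The functions $u=\sqrt{r_0}M$ and $u'=\sqrt{r_0}M'$ are even and have $L^2$ norms $1+o(1)$. Also $|u'|\ge1$ on a fixed ball, by (2.7). Uniformly in $n\ne0$,
$$\Big|\int uu'e_n\Big|^2=\Big|\int uu'\cos(2\pi n\cdot x)\Big|^2\le\|u\|_2^2\Big(\|u'\|_2^2-\int|u'|^2\sin^2(2\pi n\cdot x)\Big)\le1-c.$$
As long as $\|Y\|\le1-c_0$, Duhamel's formula gives $\|Y\|\le e^{-c_0\tau}\|Y_0\|+\tilde O(\beta)$. By continuity this holds for all $s$, which proves (2.10). ∎

### 2.4 Dispersive and Strichartz estimates

**Proposition 2.5.** *With probability at least $1-C\lambda^{-a}$, the following hold for all $|t|\le1$, $E\in J$, $f\in L^2$, and all $\chi$ supported in $[\frac18,8]$ with $\|\chi\|_{C^4}\le1$:*

1. $\|e^{-itH_1}\chi(H_1/\lambda^2)\|_{1\to\infty}\lesssim\min(\lambda^3,|t|^{-3/2})+\beta\lambda^3$;
2. $\|e^{-itH_1}\chi(H_1/\lambda^2)f\|_{L^{8/3}([0,1];L^\infty)}\lesssim\lambda^{3/4+5a}\|f\|_2$;
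3. $\|1_{(E-1/\lambda,E+1/\lambda)}(H_1)\|_{2\to\infty}\lesssim\lambda^a$.

*Proof.* At $s=1$, with $\eta(E)=r\mu$, the local law and (2.7) give
$$\operatorname{Im}(H_1-E-i\eta(E))^{-1}(x,y)=\frac{\sin(\sqrt E|x-y|)}{4\pi|x-y|}+O(\beta\lambda).\tag{2.23}$$
The choice $r=\lambda^{-2+2a}$ proves 3.

For 1, take $r=\lambda^{-3/2}$ and integrate (2.23) against $g(E)/\pi$, where $g(E)=e^{-itE}\chi(E/\lambda^2)$. The main term is the kernel of $g(-\Delta)$ on $\mathbb R^3$, which is $O(\min(\lambda^3,|t|^{-3/2}))$. The left side becomes $g_\eta(H_1)$, where $g_\eta$ is a Poisson average of $g$ at scale $\eta\sim\lambda^{-1/2}$. Since $g$ is bounded and Lipschitz uniformly in $\lambda$,
$$|g_\eta-g|(x)\lesssim\lambda^{-1/4}\lambda^4(|x|+\lambda^2)^{-2}.$$
By (2.5), $\|(H_1+\lambda^2)^{-1}\|_\star\lesssim\lambda^{-1/2}$. The error is therefore $O_{1\to\infty}(\lambda^{3-1/4})$, which proves 1.

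For 2, take $r=1/\lambda$ and $q=8/3$. Write $\hat f(E)=\int e^{itE}f(t)\,dt$. For a family of operators $Y(E)$ define
$$[Y]=\sup\Big|\int_J\langle Y(E)\hat f(E),\hat f'(E)\rangle\,dE\Big|,$$
with $f,f'$ in the unit ball of $L^{q'}([0,1];L^1)$. Put $\mathcal A_s=[\tilde G_s]$. Taking imaginary parts gives, for such $f$,
$$\int_J\big(\|GP\hat f\|_2^2+\|G^*P\hat f\|_2^2\big)\,dE\lesssim\frac{\mathcal A_s}{\lambda r_s}.\tag{2.24}$$
The Hausdorff–Young and Bernstein inequalities give
$$\int_J\|P\hat f\|_2^2\,dE\lesssim L^3\lambda^{1/2}.\tag{2.25}$$
We shall prove $\mathbb E\mathcal A_1\lesssim\lambda^{3/2+9a}$. All quantities below have polynomially bounded moments, so the exceptional events do not affect expectations.

*Step 1: the range $r_s\ge\lambda^{-a}$.* Let $\eta'=\lambda^{1+6a}$, $z'=E+i\eta'$ and $\Lambda=|-\Delta-z'|^{-1/2}$. The martingale $\Lambda V_s\Lambda$ has rate $\|\Lambda\Sigma[\Lambda^2]\Lambda\|\lesssim N/\eta'$. Frequencies above $\lambda^2$ contribute $O(\lambda^{-1/4})$ to its norm. Lemma A.2 and a net in $E$ thus give $\|\Lambda V_s\Lambda\|=o(1)$ w.o.p. Also $\|(\omega^2-1)V_s\|_\infty=o(\eta')$. By Lemma 2.3,
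$$\mathcal G:=(H_s-z')^{-1}=\omega\Lambda T\Lambda\omega,\qquad\|T\|\le2.$$

We have
$$\Lambda^2\lesssim L^{-2}+P\sum_\eta\frac{\eta}{(\Delta+E)^2+\eta^2},$$
where $\eta=2^j\eta'\le L^2$. In the time variable, each summand is convolution with $\pi e^{-\eta|t|}e^{it\Delta}P$. For $|t|\le c/L$ we have $\|e^{it\Delta}P\|_{1\to\infty}\lesssim\min(L^3,|t|^{-3/2})$ [BGT], and larger times are exponentially damped. Young's inequality and (2.25) give $[P\mathcal GP]\lessapprox L^{3/2}$.

Finally $|z_s-z'|\lesssim\eta'$, and
$$G=\mathcal G+(z_s-z')\mathcal G^2+(z_s-z')^2\mathcal GG\mathcal G.$$
Using $\eta'\mathcal G^*\mathcal G=\operatorname{Im}\mathcal G$, we obtain
$$\mathcal A_s\lesssim\frac{\eta'}{\lambda r_s}[P\mathcal GP]\lesssim\lambda^{3/2+9a}.\tag{2.26}$$

*Step 2: the range $r_s<\lambda^{-a}$.* Let $k=2j+1$ be a large integer depending only on $a$, and put $\theta=\lambda^{a/k}r_s$. For $1\le i\le k$, let $\mathbb E_i$ average over the increment of $V$ on $[s-i\theta,s-(i-1)\theta]$. Set
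$$\mathcal F=\prod_{i=1}^k(1-\mathbb E_i)\,\tilde G_s.$$
Conditional expectations contract $\mathbb E[\,\cdot\,]$, and all the $\mathbb E_i\tilde G_s$ have the same law. Expanding the product gives
$$\mathbb E\mathcal A_s\le2^k\,\mathbb E[\mathbb E_1\tilde G_s]+\mathbb E[\mathcal F].\tag{2.27}$$
By (2.9), (2.24) and (2.25), w.o.p. $[PGDGP]\lesssim\beta r_s^{-1}(\mathcal A_s+\lambda)$. Integrating (2.6) over $[s-\theta,s]$ therefore gives
$$\mathbb E[\mathbb E_1\tilde G_s]\le\mathbb E\mathcal A_{s-\theta}+C\beta\log\lambda\,\Big(\sup_{s'\le s}\mathbb E\mathcal A_{s'}+\lambda\Big).\tag{2.28}$$

To estimate $\mathcal F$, consider $K(t,x,y)=\int_Je^{itE}\tilde G_s(x,y)\,dE$. Its $k$-th derivative with respect to the potential is, up to sign, a sum of $k!$ permutations of
$$\int_Je^{itE}g_x(w_1)G(w_1,w_2)\cdots G(w_{k-1},w_k)g_y(w_k)\,dE.$$
Now put $Z=r_sG(E)\circ\overline{G(E')}$ and $u_x=g_x(E)\overline{g_x(E')}$. Taking the $L^2$ norm in $w_1,\dots,w_k$ gives
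$$r_s^k\|\nabla^kK\|_{HS}^2\lesssim r_s\iint_{J^2}\|Z^ju_x\|_2\,\|Z^ju_y\|_2\,dE\,dE'.\tag{2.29}$$

By (2.14), (2.16) and (2.10), there is $c=c(a)\in(0,a]$ such that w.o.p.
$$\|u_x\|_1\lesssim r_s^{-1},\quad\|u_x\|_2\lesssim\lambda^{3/2},\quad\|Z\|_{1\to1}\le2,\quad\|Zu\|_2\le|\vartheta|\,\|u\|_1+\lambda^{-c}\|u\|_2.$$
Choose $j\ge4/c$. Then $\|Z^ju_x\|_2\lesssim r_s^{-1}$. If $|E-E'|\ge r_s\lambda^{1+a}$, then $|\vartheta|\lesssim\lambda^{-a}$, so $\|Z^ju_x\|_2\lesssim\lambda^{-2}$. Hence (2.29) is bounded, in every $L^m(\mathbb P)$, by a constant times
$$r_s\cdot r_s^{-2}\cdot\lambda^2\cdot r_s\lambda^{1+a}=\lambda^{3+a}.$$

Lemma A.1 now shows that $\prod_i(1-\mathbb E_i)K(t,x,y)$ is $O(\lambda^{3/2+a})$ in every $L^m(\mathbb P)$. It has frequencies at most $2L$ in $x$ and $y$. Bernstein's inequality with $m$ large, followed by Young's inequality in time, gives $\mathbb E[\mathcal F]\lesssim\lambda^{3/2+2a}$.

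Put $\alpha_s=\sup_{s'\le s}\mathbb E\mathcal A_{s'}$. The time $s-\theta$ increases with $s$, so (2.26)–(2.28) give, after absorption,
$$\alpha_s\le C_k(\alpha_{s-\theta}+\lambda^{3/2+9a}).$$
Each application multiplies $r_s$ by $1+\lambda^{a/k}$. After at most $k/a+1$ applications we reach the range of Step 1. Thus $\mathbb E\mathcal A_1\lesssim\lambda^{3/2+9a}$, and $\mathcal A_1\le\lambda^{3/2+10a}$ with probability at least $1-C\lambda^{-a}$.

*Step 3: conclusion.* Let $u=e^{-itH_1}u_0$, with $u_0$ spectrally supported in $[\lambda^2/8,8\lambda^2]$. Take a Schwartz function $\kappa\ge1$ on $[0,1]$ with compactly supported Fourier transform, and put $v=\kappa(t)u$. Then $\hat v$ is supported in $J$, and $\int_J\|(H_1-z_1)\hat v\|_2^2\,dE\lesssim\|u_0\|_2^2$.

The identity $\langle\hat v,P\hat f\rangle=\langle(H_1-z_1)\hat v,G^*P\hat f\rangle$ and (2.24) give $\|Pu\|_{L^qL^\infty}\lesssim\mathcal A_1^{1/2}\|u_0\|_2$. By (2.5),
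$$\|P^\perp u\|_\infty\lesssim\lambda^{-2a}\big(\|u\|_\infty+\|\lambda^{-2}H_1u\|_\infty\big).$$
The function $\lambda^{-2}H_1u$ is a solution of the same kind as $u$. So this term is absorbed in the best constant of the estimate, which is finite. This proves 2. ∎

We now return to the limiting operator.

**Theorem 2.6.** *There is $c>0$ such that almost surely, for all $\nu\ge1$, $|t|\le1$ and $8/3<q\le\infty$,*
$$\|e^{-itH}S_\nu\|_{1\to\infty}\lesssim\nu^3\big((1+\nu^2|t|)^{-1}+\nu^{-c}\big),\tag{2.30}$$
$$\|e^{-itH}S_\nu f\|_{L^q([0,1];L^\infty)}\lesssim_q\nu^{\frac32-\frac2q}\|f\|_2.\tag{2.31}$$
*Moreover, $H\varphi=E\varphi$ implies $\|\varphi\|_\infty\lesssim_\epsilon E^\epsilon\|\varphi\|_2$ for every $\epsilon>0$.*

*Proof.* The operator $H_1-\inf\operatorname{spec}H_1$ has the law of $-\Delta+\psi_{1/\varepsilon}\xi$ shifted to have bottom $0$. W.o.p. $|\inf\operatorname{spec}H_1|\le\lambda^{7/4}$. So Proposition 2.5 holds for the shifted regularized operator, with slightly smaller spectral intervals.

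For each $\lambda$, with probability at least $1-C\lambda^{-a}$, the estimates hold for infinitely many $\varepsilon$ of the sequence. They pass to norm resolvent limits by lower semicontinuity. By Borel–Cantelli they hold for $H$ at all large dyadic $\lambda$, with $\chi$ supported in $[\frac14,4]$ and $E\in[\lambda^2/4,4\lambda^2]$. This holds simultaneously for a sequence of values $a\to0$, and the eigenfunction bound follows.

Decompose $S_\nu$ dyadically in the spectrum, using (2.3) for the bounded part. Since $\min(\lambda^3,|t|^{-3/2})\le\lambda/|t|$, summation gives (2.30). It also gives (2.31) for $q=8/3$, with a loss $\nu^\epsilon$ for every $\epsilon>0$.

We remove the loss as in [KV]. Split the $TT^*$ kernel $e^{-i(t-s)H}S_\nu^2$ at $|t-s|=\nu^{-2+c}$. By (2.30) and Young's inequality, the short-time part maps $L^{q'}L^1$ to $L^qL^\infty$ with norm $O(\nu^{3-4/q})$ for all $q>2$. The long-time part therefore has norm $O(\nu^{3/2+\epsilon})$ at $q=8/3$. It has norm $O(\nu^{3-c})$ at $q=\infty$. Interpolation, with $\epsilon$ small, proves (2.31). ∎

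## 3 The nonlinear Schrödinger equation

We fix a realization of the noise for which Corollary 2.2 and Theorem 2.6 hold. The rest of the argument is deterministic. Put
$$F(u)=|u|^{p-1}u,\qquad\mathcal E(u)=\tfrac12\|u\|_{\mathscr H^1}^2+\tfrac1{p+1}\|u\|_{p+1}^{p+1}.$$

**Theorem 3.1.** *Let $1<p\le5$ and $u_0\in\mathscr D(\sqrt H)$. Then (1.1) has a unique mild solution*
$$u\in C(\mathbb R;\mathscr D(\sqrt H))\cap L^4_{\rm loc}(\mathbb R;L^\infty).$$
*It conserves mass and energy. For each $T$, the map $u_0\mapsto u$ is continuous from $\mathscr D(\sqrt H)$ to $C([-T,T];\mathscr D(\sqrt H))$, and it is Lipschitz in the $L^2$ norm on bounded subsets of $\mathscr D(\sqrt H)$. If $u_0\in\mathscr D(H)$, then $u\in C(\mathbb R;\mathscr D(H))\cap C^1(\mathbb R;L^2)$.*

We call a solution *strong* if it lies in $C\mathscr H^2\cap C^1L^2$. Strong solutions conserve mass and energy. The theorem will follow from an a priori bound.

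**Proposition 3.2.** *For every $\mathcal E_0$ there are $T_0,C_0>0$ such that $\|u\|_{L^4(I;L^\infty)}\le C_0$ for every strong solution of energy at most $\mathcal E_0$ on a compact interval $I$ of length at most $T_0$.*

### 3.1 A priori bounds and subcritical powers

Let $u$ be such a solution on $I=[t_-,t_+]$, with $|I|\le1$. Constants may now depend on $\mathcal E_0$, and $\mu,\nu$ denote dyadic frequencies. Put
$$u_\nu=S_\nu u,\qquad\Pi_\nu=S_\nu-S_{\nu/2},\qquad B_\mu(I)=\int_I\|u_\mu\|_\infty^{p-1}dt,$$
$$d_\nu(t)=\|\min(\nu^{1/2}H^{1/4},H/\nu)u(t)\|_2,\qquad d_\nu^*=\sup_Id_\nu.$$
We allow $\mu=\infty$, with $u_\infty=u$ and $d_\infty^*=0$, and we write $B=B_\infty(I)$. For $\nu\le\mu$ we have $\|u_\nu\|_\infty\lesssim\min(\nu^{1/2},\|u_\mu\|_\infty)$.

The spectral theorem gives $\sum_\nu d_\nu(t)^2\lesssim1$. Moreover, for $\nu\ge1$,
$$\nu\|u-u_\nu\|_2+\nu^{\frac12}\|u-u_\nu\|_3+\nu^{-1}\big(\|Hu_\nu\|_2+\|F(u_\nu)\|_2+\|\partial_tu_\nu\|_2\big)\lesssim d_\nu.\tag{3.1}$$
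The first three terms are bounded by the spectral theorem and (2.3). For the fourth, use $\|u_\nu\|_{10}^5\le\|u_\nu\|_6^3\|u_\nu\|_\infty^2\lesssim\|Hu_\nu\|_2$. For the last, use the equation and
$$\|S_\nu(F(u)-F(u_\nu))\|_2\lesssim\nu^{3/2}\|F(u)-F(u_\nu)\|_1\lesssim\nu^{3/2}\|u-u_\nu\|_3.$$

The space $\mathscr H^1=\phi H^1$ need not be stable under $F$. We therefore pass to the variable $y_\nu=\Pi_\nu u+H^{-1}\Pi_\nu F(u_\nu)$, which solves
$$(i\partial_t-H)y_\nu=\Pi_\nu\big(F(u)-F(u_\nu)\big)+iH^{-1}\Pi_\nu\,\partial_tF(u_\nu).\tag{3.2}$$
Both $\Pi_\nu$ and $\nu^2H^{-1}\Pi_\nu=S_\nu\int_0^3e^{-\theta H/\nu^2}d\theta$ are $S_\nu$ times an operator bounded on every $L^\ell$.

**Lemma 3.3.** *We have $\sum_{\nu\geq1}(d_\nu^*)^2\lesssim(1+B)^2$. For $\frac12\le\mu_0<\mu\le\infty$,*
$$\int_I\|u_\mu\|_\infty^4\,dt\lesssim\int_I\|u_{\mu_0}\|_\infty^4\,dt+(1+B_\mu+Bd_\mu^*)^3\sup_{\mu_0<\nu\le\mu}\nu^{-\frac12}\|\Pi_\nu u\|_{L^\infty(I\times\mathbb T^3)}.\tag{3.3}$$

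*Proof.* For $1\le\nu\le\mu$, split $F(u)-F(u_\nu)$ at $F(u_\mu)$. By (3.1), the initial value and the right side of (3.2) are $S_\nu$ applied to functions of size $O(c_\nu/\nu)$, in $L^2$ and $L^1L^2$ respectively. Here
$$c_\nu=d_\nu(t_-)+\int_I\|u_\mu\|_\infty^{p-1}d_\nu\,dt+\frac\nu\mu Bd_\mu^*,\qquad\|c\|_{\ell^2(\nu\le\mu)}\lesssim1+B_\mu+Bd_\mu^*.$$

Integrating $\partial_tF(u_\nu)$ in time gives $\|F(u_\nu)\|_{L^\infty L^2}\lesssim\nu c_\nu$. Hence $\nu\|\Pi_\nu u\|_{L^\infty L^2}\lesssim c_\nu$. The first assertion follows by taking $\mu=\infty$, since
$$d_\nu\lesssim\sum_{\nu'\ge1}\min\big(\nu'/\nu,(\nu/\nu')^{1/2}\big)\,\nu'\|\Pi_{\nu'}u\|_2.$$

By (2.31), $\nu^{1/6}\|y_\nu\|_{L^3L^\infty}\lesssim c_\nu$. At each time,
$$\sum_{\nu\le\mu}\nu^{\frac12}\|H^{-1}\Pi_\nu F(u_\nu)\|_\infty^3\lesssim\sum_{\nu\ge1}\nu^{-\frac{11}2}\min(\nu^{\frac12},\|u_\mu\|_\infty)^{3p}\lesssim\|u_\mu\|_\infty^{p-1}.$$
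Therefore
$$\sum_{\nu\le\mu}\nu^{1/2}\|\Pi_\nu u\|_{L^3L^\infty}^3\lesssim(1+B_\mu+Bd_\mu^*)^3.$$
Now (3.3) follows from the elementary inequality
$$\Big(\sum_\nu x_\nu\Big)^4\lesssim\Big(\sup_\nu\nu^{-1/2}x_\nu\Big)\sum_\nu\nu^{1/2}x_\nu^3,\qquad x_\nu\ge0.\tag{3.4}$$
To see (3.4), sum $\min(b\nu^{1/2},b'\nu^{-1/6})$ over dyadic $\nu$, which gives $O(b^{1/4}b'^{3/4})$. ∎

*Proof of Proposition 3.2 for $p<5$.* Lemma 3.3 gives $\|u\|_{L^4L^\infty}^4\lesssim(1+B)^3$. Hölder's inequality gives $B\le|I|^{(5-p)/4}\|u\|_{L^4L^\infty}^{p-1}$. A continuity argument concludes. ∎

### 3.2 The energy-critical power

Let $p=5$. Call $(t,x,\nu)$ a *bubble* if $|\Pi_\nu u(t,x)|\ge c_1\nu^{1/2}$, where $c_1=c_1(\mathcal E_0)$ is small.

**Lemma 3.4.** *There is $\delta_0>0$ with the following property. Suppose $I'\subset I$, $B_\mu(I')=1$, $B_{\mu_0}(I')\le\delta_0$ and $Bd_\mu^*\le1$. Then there is a bubble with $t\in I'$, $\mu_0<\nu\le\mu$ and $\nu\gtrsim|I'|^{-1/2}$. It persists, with half its size, on a subinterval of $I'$ of length $c\nu^{-2}$.*

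*Proof.* Since $B_{\mu_0}(I')\lesssim\mu_0^2|I'|$, we may increase $\mu_0$ so that $\mu_0\gtrsim|I'|^{-1/2}$. For small $\delta_0$ we necessarily have $\mu_0<\mu$, and (3.3) on $I'$ gives the bubble. Persistence follows from $\|\partial_t\Pi_\nu u\|_\infty\lesssim\nu^{5/2}$. ∎

**Lemma 3.5.** *For $1\le\mu\le\mu'$ and $t,t'\in I$,*
$$|\mathcal E(u_\mu(t))-\mathcal E(u_\mu(t'))|\lesssim(1+B)(d_\mu^*)^2,$$
$$\mathcal E(u_{\mu'}(t))-\mathcal E(u_\mu(t))\ge\tfrac12\|(u_{\mu'}-u_\mu)(t)\|_{\mathscr H^1}^2-C(d_\mu^*)^2.$$

*Proof.* With $v=u_\mu$, the equation gives
$$\frac d{dt}\mathcal E(v)=\operatorname{Re}\langle F(v)-F(u),S_\mu\partial_tv\rangle+\operatorname{Re}\langle F(v),\partial_t(1-S_\mu)v\rangle.$$
Integrate the second term by parts in time and apply (3.1). This proves the first bound. The second follows from the convexity of the potential energy and from $\|Hv+F(v)\|_2\|u_{\mu'}-v\|_2\lesssim d_\mu^2$. ∎

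We use the following theorem of Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT]. For data in $\dot H^1(\mathbb R^3)$, the equation
$$i\partial_tU=-\Delta U+|U|^4U\tag{3.5}$$
has a global solution, which is unique in $C\dot H^1\cap L^{10}_{t,x}$ and conserves the energy. Its Strichartz norms, including $L^4(\mathbb R;L^\infty)$, are bounded in terms of the energy. Moreover $e^{-it\Delta}U(t)$ has a limit $U_-$ in $\dot H^1$ as $t\to-\infty$.

For $\mu_n\to\infty$ and $x_n\in\mathbb T^3$, put $\mathcal T_nf=\mu_n^{-1/2}f(x_n+\cdot/\mu_n)$.

**Lemma 3.6.** *(i) Suppose $f_n$ is bounded in $\mathscr H^1$ and $\mathcal T_nf_n\to f$ in $L^2_{\rm loc}$. If $\operatorname{Re}\zeta>0$, then $\mathcal T_ne^{-\zeta H/\mu_n^2}f_n\to e^{\zeta\Delta}f$ locally uniformly.*

*(ii) Let $u^n$ be strong solutions on $I_n\ni t_n$, with energy at most $\mathcal E_0$ and with bounded $L^4L^\infty$ norms. Along a subsequence, $\mathcal T_nu^n(t_n+t/\mu_n^2)$ converges in $L^2_{\rm loc}$, locally uniformly on the limiting time interval. The limit is the restriction of a global solution of (3.5) with energy $O(1)$.*

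*Proof.* Divide by $\phi$. The rescaled functions have gradients bounded in $L^2$ and are bounded in $L^6$, on a rescaled fundamental domain. Their evolutions are $\frac12$-Hölder in time with values in $L^2$. This gives compactness.

Along a subsequence the rescaled $\phi$ converges locally uniformly to a positive constant, and $V/\mu_n^2\to0$. So the weak formulations converge to the Euclidean equations.

In (i), apply this to $\theta\mapsto e^{-\theta\zeta H/\mu_n^2}f_n$ and use uniqueness for the linear equation in $L^\infty\dot H^1$. The convergence is locally uniform by (2.3) and the De Giorgi–Nash estimate.

In (ii), the limit lies in $L^\infty\dot H^1\cap L^4L^\infty$. Its nonlinearity therefore lies in $L^1\dot H^1$. So the limit satisfies Duhamel's formula and belongs to $C\dot H^1\cap L^{10}_{t,x}$, where uniqueness holds. ∎

*Proof of Proposition 3.2 for $p=5$.* If the statement fails, then for every $B\ge1$ there are solutions $u^n$ on intervals $I_n$, with $|I_n|\to0$ and $B_\infty(I_n)=B$. We show that $B\le C(\mathcal E_0)$. The constants $c,C$ below do not depend on $B$. We pass to subsequences freely, and consider only bubbles with $\nu\ge|I_n|^{-1/4}$.

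*Step 1: there are boundedly many scales.* Suppose there are bubbles with frequencies $\lambda_n^1,\dots,\lambda_n^m$, where $\lambda_n^{j+1}/\lambda_n^j\to\infty$. By Lemma 3.3, we can choose
$$\gamma_n^0\ll\lambda_n^1\ll\gamma_n^1\ll\dots\ll\lambda_n^m\ll\gamma_n^m,\qquad d^*_{\gamma_n^j}\to0.$$
At the time of the $j$-th bubble, (2.3) gives
$$\|u_{\gamma^j}-u_{\gamma^{j-1}}\|_{\mathscr H^1}\ge\|\Pi_{\lambda^j}u\|_{\mathscr H^1}\ge c.$$
By Lemma 3.5, $\mathcal E(u_{\gamma^j})-\mathcal E(u_{\gamma^{j-1}})\ge c-o(1)$ at all times in $I_n$. Summing in $j$ gives $m\le C$.

Take $m$ maximal. Then every bubble frequency is within a factor independent of $n$ of some $\lambda_n^j$. By Lemma 3.3 we can choose $\mu_n^j$ below all bubble frequencies of the $j$-th family, with $\lambda_n^j/\mu_n^j$ bounded and $Bd^*_{\mu_n^j}\le1$. Put $\mu_n^{m+1}=\infty$.

Lemma 3.4, with $\mu_0=\frac12$, gives $B_{\mu^1}(I_n)<1$ for large $n$. It remains to prove
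$$\limsup_nB_{\mu^{j+1}}(I_n)\le C\big(1+\limsup_nB_{\mu^j}(I_n)\big).$$

Write $\mu=\mu_n^j$ and $\mu'=\mu_n^{j+1}$. Let $\delta\le\delta_0$ be a small constant, chosen below in terms of $\mathcal E_0$. Subdivide $I_n$ into at most $1+B_\mu(I_n)/\delta$ intervals on which $B_\mu\le\delta$. It suffices to bound $B_{\mu'}(I_n')$ for a sequence of such intervals. We now write $t_-$ for the left endpoint of $I_n'$.

Suppose that $I_n'$ contains $Q$ intervals with disjoint interiors, each with $B_{\mu'}=1$. Lemma 3.4 gives a bubble $(t_n^i,x_n^i,\nu_n^i)$ in each of them, with $\nu_n^i/\mu$ bounded above and below. We may assume that these ratios are constant, and that all rescaled distances in time and space converge in $[0,\infty]$. Put $i$ and $i'$ in the same *class* if $\mu^2|t_n^i-t_n^{i'}|$ stays bounded. We must show that $Q\le C$.

*Step 2: each class has boundedly many elements.* Fix a class and a common time origin. Group its bubbles according to whether their rescaled spatial distance stays bounded. By Lemma 3.6, each group produces a solution $U$ of (3.5).

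This solution contains a bubble, so $\|\nabla U(0)\|_2\ge c$ by energy conservation. The groups separate in space, so lower semicontinuity gives $\sum\|\nabla U(0)\|_2^2\le C$. Hence there are at most $C$ groups.

By persistence, the bubbles of one group each contribute at least $c$ to $\|U\|_{L^4L^\infty}^4\le C$, on disjoint time intervals. So each group has at most $C$ elements.

*Step 3: there are boundedly many classes.* Consider the free waves $\ell_\nu(t)=e^{-i(t-t_-)H}y_\nu(t_-)$. By (3.1) and (2.31),
$$\sum_\nu\nu^{1/2}\|\ell_\nu\|_{L^3([t_-,t_-+1];L^\infty)}^3\lesssim\sum_\nu d_\nu(t_-)^3\lesssim1.\tag{3.6}$$
All classes but at most one satisfy $\mu^2(t_n^i-t_-)\to\infty$. Fix such a class, one of its bubbles at $(t_n,x_n)$, and the corresponding limit $U$.

We have $\|U\|_{L^4L^\infty}\ge c$. Duhamel's formula gives, on each interval $(-\infty,t]$,
$$\|U\|_{L^4L^\infty}\le\|e^{it\Delta}U_-\|_{L^4L^\infty}+C\|U\|_{L^4L^\infty}^4.$$
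By continuity, $\|e^{it\Delta}U_-\|_{L^4L^\infty}\ge c$. Apply (3.4) and the Euclidean $L^3L^\infty$ estimate. They give a point $(t_*,x_*)$ and $\nu_*\in2^{\mathbb Z}$ with
$$|\Pi_{\nu_*}e^{it_*\Delta}U_-(x_*)|\ge c_2\nu_*^{1/2}.$$
Here $\Pi_{\nu_*}$ is defined with $-\Delta$, and $c_2$ depends only on $\mathcal E_0$.

Put $\nu=\nu_*\mu$, $t'=t_n+t_*/\mu^2$, $x'=x_n+x_*/\mu$ and $t_K=t_n-K/\mu^2$. By scattering and Lemma 3.6, for large $K$ and then large $n$,
$$\big|e^{-i(t'-t_K)H}\Pi_\nu u(t_K)\big|(x')\ge\tfrac12c_2\nu^{1/2}.\tag{3.7}$$
We compare this quantity with $\ell_\nu(t',x')$. By (2.30),
$$\|e^{-i(t'-s)H}S_\nu\|_{1\to\infty}\le\kappa\nu^3\qquad(t_-\le s\le t_K),$$
where $\kappa\to0$ as $n\to\infty$ and then $K\to\infty$.

First consider the correction $H^{-1}\Pi_\nu F(u_\nu)$ at time $t_K$. Interpolation gives $\|e^{-i(t'-t_K)H}S_\nu\|_{6/5\to\infty}\lesssim\kappa^{2/3}\nu^{5/2}$, and $\|F(u_\nu)\|_{6/5}\lesssim1$. So the correction contributes $O(\kappa^{2/3}\nu^{1/2})$.

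Next consider the Duhamel integral of (3.2) over $[t_-,t_K]$. Pointwise,
$$|F(u)-F(u_\nu)|+\nu^{-2}|\partial_tF(u_\nu)|\lesssim(|u_\mu|^4+v^4)\,w,$$
where
$$v=|u-u_\mu|+|u_\nu-u_\mu|,\qquad w=|u-u_\nu|+\nu^{-2}|\partial_tu_\nu|.$$
By (3.1), $\|w\|_2\lesssim1/\nu$ and $\|v\|_2\lesssim_{\nu_*}1/\nu$. Split the two forcing terms accordingly.

The part bounded by $|u_\mu|^4w$ has $L^1L^2$ norm $O(\delta/\nu)$, so it contributes at most $C\delta\nu^{1/2}$.

The other part has $L^{4/3}L^1$ norm $O_{\nu_*}(B^{3/4}\nu^{-2})$. It is tested against $e^{-i(t'-s)H}S_\nu\delta_{x'}$. This function is $O(\nu^{7/3})$ in $L^3L^\infty$ by (2.31), and it is at most $\kappa\nu^3$. It is therefore $O(\kappa^{1/4}\nu^{5/2})$ in $L^4L^\infty$. So this part contributes $O_{\nu_*,B}(\kappa^{1/4}\nu^{1/2})$.

Choose $\delta$ with $C\delta\le c_2/8$, then $K$ and $n$ large. From (3.7) we get $|\ell_\nu(t',x')|\ge c_2\nu^{1/2}/4$. Since $\|\partial_t\ell_\nu\|_\infty\lesssim\nu^{5/2}$, the class contributes at least $c$ to the left side of (3.6). Different classes contribute on disjoint time intervals, so there are at most $C$ of them.

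Thus $Q\le C$, and induction on $j$ gives $B\le C(\mathcal E_0)$. ∎

### 3.3 Strong solutions and energy solutions

*Proof of Theorem 3.1.* Gronwall's inequality shows that two mild solutions in $CL^2\cap L^4L^\infty$ satisfy
$$\|u(t)-v(t)\|_2\le\|u(0)-v(0)\|_2\exp\Big(C\Big|\int_0^t\big(\|u\|_\infty^{p-1}+\|v\|_\infty^{p-1}\big)\,ds\Big|\Big).\tag{3.8}$$
This proves uniqueness.

Let $u_0\in\mathscr H^2$. The truncated nonlinearity $\min(|u|,k)^{p-1}u$ is Hamiltonian, gauge invariant and globally Lipschitz on $L^2$. By [Ca, Theorem 3.3.1], the truncated equation has a global strong solution that conserves mass and energy. Since $\mathscr H^2\subset L^\infty$, letting $k\to\infty$ gives a maximal strong solution of (1.1), which continues as long as $\|u\|_\infty$ stays bounded.

On any bounded interval of existence, Proposition 3.2 bounds $\|u\|_{L^4L^\infty}$. Applying (3.8) to time translates of $u$ then bounds $\|\partial_tu\|_2$. The form of $H=H_\phi+V$ gives
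$$\operatorname{Re}\langle Hu,\phi F(u/\phi)\rangle\ge0.$$
Testing the equation against $\phi F(u/\phi)$ therefore yields $\|F(u)\|_2\lesssim\|\partial_tu\|_2$. Hence $\|Hu\|_2$ and $\|u\|_\infty$ stay bounded, and the solution is global.

For $u_0\in\mathscr H^1$, approximate $u_0$ in $\mathscr H^1$ by data in $\mathscr H^2$. By Proposition 3.2 and (3.8), the solutions converge in $C([-T,T];L^2)$ and are bounded in $L^\infty\mathscr H^1\cap L^4L^\infty$. Their nonlinearities converge in $L^1L^2$. The limit is thus a mild solution that conserves mass and satisfies $\mathcal E(u(t))\le\mathcal E(u_0)$. Uniqueness and time reversal turn this into an equality. The Lipschitz bound follows from (3.8).

Finally, let $u_0^n\to u_0$ in $\mathscr H^1$ and $t_n\to t$. Then $u^n(t_n)\to u(t)$ in $L^2$ and weakly in $\mathscr H^1$, and the energies converge. Both terms of $\mathcal E$ are weakly lower semicontinuous, so each of them converges. The convergence is therefore strong in $\mathscr H^1$. This proves continuity in time and in the data. ∎

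## A Gaussian inequalities

**Lemma A.1** (see [Pi]). *Let $f$ be a locally Lipschitz Hilbert-valued function of a standard Gaussian vector, and let $2\le m<\infty$. Then*
$$\|f-\mathbb Ef\|_{L^m}\lesssim_m\big\|\,\|\nabla f\|_{HS}\big\|_{L^m}.$$
*A real $1$-Lipschitz function satisfies $\mathbb P(|f-\mathbb Ef|\geq t)\le2e^{-t^2/2}$.*

Suppose that $f$ is a smooth function of a sum of independent Gaussian vectors, and that $\mathbb E_1,\dots,\mathbb E_k$ average over $k$ of them, each of covariance at most $\theta$. Applying the first inequality conditionally in each of these vectors gives
$$\Big\|\prod_i(1-\mathbb E_i)f\Big\|_{L^m}\lesssim_{m,k}\theta^{k/2}\big\|\,\|\nabla^kf\|_{HS}\big\|_{L^m}.$$

The next lemma is a continuous-time form of the matrix Freedman inequality [Tr].

**Lemma A.2.** *Let $d\mathcal M=\sum_jA_j\,dB_j$ be a martingale of matrices of size at most $\lambda^C$, with $\mathcal M_0=0$. Suppose that its rate*
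$$v=\max\Big(\Big\|\sum_jA_jA_j^*\Big\|,\Big\|\sum_jA_j^*A_j\Big\|\Big)$$
*is at most $\lambda^C$. Then w.o.p., for all $s\le1$,*
$$\|\mathcal M_s\|\le2\log\lambda\,\Big(\lambda^{-2}+\int_0^sv\Big)^{1/2}.$$

*Proof.* By Hermitian dilation we may assume that $\mathcal M$ is Hermitian. For Hermitian $X$ and $A$, the second derivative of $\operatorname{tr}e^{X+tA}$ at $t=0$ is at most $\operatorname{tr}(e^XA^2)$. By Itô's formula, $\operatorname{tr}\exp(\theta\mathcal M_s-\frac{\theta^2}2\int_0^sv)$ is therefore a supermartingale. Taking $\theta=\pm y^{-1}\log\lambda$ gives
$$\mathbb P\Big(\exists s:\ \|\mathcal M_s\|\ge y\log\lambda,\ \int_0^sv\le y^2\Big)\le\lambda^{C'}e^{-(\log\lambda)^2/2}.$$
Sum over dyadic $y$. ∎

If $d\mathcal M=\int A_w\,dV(w)\,dw$, Bessel's inequality bounds the rate by the larger of $\|\int A_wA_w^*\,dw\|$ and $\|\int A_w^*A_w\,dw\|$. For vectors it is at most $\int\|A_w\|_2^2\,dw$.
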